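# Loop Expansion to All Orders for Weakly Interacting Bosons at Finite Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop expansion of the grand potential of bosons with a lattice-regularized contact interaction is asymptotic to all orders at finite temperature, with the thermodynamic limit taken first. The estimate is two-sided, holds in every dimension, and extends to all local gauge-invariant correlation functions. Condensation is not assumed. In three or more dimensions, we determine the exact leading gain over the Hartree–Fock–Bogoliubov minimum. It consists of the three-quasiparticle term considered by Kirikoshi, Kohno, and Kita and a strictly positive Beliaev–Landau term of the same order. For their spherical momentum cutoff, we construct density matrices that attain both gains.

## 1. Introduction

The variational principle bounds the grand potential from above by means of a trial density matrix. For a Bose gas, Gaussian density matrices give the Hartree–Fock–Bogoliubov (HFB) theory. Kirikoshi, Kohno, and Kita [1] went further by including 3/2-body processes, in which three quasiparticles are created or annihilated together. For a contact interaction with a momentum cutoff, they found numerically that the free energy falls below the HFB value by a relative amount of order $a^3\bar n$, where $a$ is the scattering length and $\bar n$ the density. Their calculation truncates a Luttinger–Ward functional and does not estimate the distance to the exact value.

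The order $a^3\bar n$ is the two-loop order of perturbation theory, which has been studied formally in the continuum [2,3] and on lattices [4]. Rigorous results at finite temperature have reached the one-loop, or Bogoliubov, order. For the dilute gas, the leading interaction term is known [6], as is the Lee–Huang–Yang term at low temperatures [7]. An upper bound containing the Bogoliubov correction below the critical temperature was obtained very recently [8]. Matching one-loop bounds hold in the mean-field limit in a fixed box [9]. Beyond one loop, there are an upper bound at zero temperature [10] and expansions in a fixed volume [11]. All-order expansions in infinite volume are known for classical spin systems [12].

Here we show that the loop series describes the exact finite-temperature quantum gas to every order in the thermodynamic limit (Theorem 1). We work in the weak-coupling regime of Ref. [1], with the cutoff provided by a lattice. To our knowledge, two-sided control beyond one loop has not previously been obtained for a Bose gas in this setting. We then identify the exact gain over HFB theory (Theorem 2) and prove the corresponding upper bound for the cutoff used in Ref. [1] (Theorem 3).

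The proof combines moment bounds with integration-by-parts identities, as Bricmont et al. and Giuliani and Ott did for classical spins [12]. Their infrared bounds are unavailable here. We use instead the diamagnetic inequality, coherent states [14], and the hole-filling idea of elliptic theory [15]. The recursion extends Gaudin's derivation of Wick's theorem [13], and the density–phase variables are those of Popov [5].

Section 2 derives the moment bounds and compares the exact and perturbative Green's functions. Section 3 gives the results for the grand potential, and Section 4 is a summary. The Appendix treats the spherical cutoff. We set $\hbar=k_B=1$ and take the chemical potential as the unit of energy.

## 2. Formulation

### 2.1 Hamiltonian

On the torus $(\mathbb Z/L\mathbb Z)^d$ with $V=L^d$ sites, let

$$
H=t\sum_{\langle xy\rangle}(c_x-c_y)^\dagger(c_x-c_y)-\sum_xc_x^\dagger c_x+\frac U2\sum_xc_x^{\dagger2}c_x^2 .\tag{2.1}
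$$

The free and Bogoliubov energies are $\varepsilon_k=2t\sum_i(1-\cos k_i)$ and $E_k=\sqrt{\varepsilon_k(\varepsilon_k+2)}$. With $\beta=1/T$, the grand potential per site is

$$
\omega=-\lim_{L\to\infty}\frac TV\ln\mathrm{Tr}\,e^{-\beta H}.
$$

For $d=3$, the identifications $t=1/2m$ and $U=4\pi a/m$ give $a^3\bar n\simeq U^2/(8\pi t)^3$. Thus $U\to0$ at fixed $t$ means $a^3\bar n\to0$ at a fixed ratio of the cutoff to the healing wavenumber, as in Ref. [1].

We fix $t,T_0>0$, assume $T\ge T_0$, and put

$$
g=\sqrt{UT},\qquad \lambda=\ln(1/g),\qquad \Phi_x=\sqrt U\,c_x .
$$

Constants $C$ may depend on $d,t,T_0$ and on the orders and sizes under discussion. In Section 2 they are independent of $g$, $T$, $L$, and positions. We always take $g$ small and $L\ge3\lambda^2$.

We have $[\Phi_x,\Phi_y^\dagger]=\beta g^2\delta_{xy}$ and

$$
K=\beta\Big(H+\frac V{2U}\Big)=g^{-2}:\!\mathcal E(\Phi)\!:,\qquad
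\mathcal E(\phi)=t\sum_{\langle xy\rangle}|\phi_x-\phi_y|^2+\frac12\sum_x(|\phi_x|^2-1)^2,\tag{2.2}
$$

where the colons denote normal ordering. Let $Z=\mathrm{Tr}\,e^{-K}$, $\Gamma=e^{-K}/Z$, and $\langle A\rangle=\mathrm{Tr}\,\Gamma A$.

The gauge-invariant fluctuation operators are

$$
w_{xy}=g^{-1}(\Phi_x^\dagger\Phi_y-1),\qquad q_x=w_{xx},\qquad j_{xy}=\frac{w_{xy}-w_{yx}}{2i}.\tag{2.3}
$$

A *word* is a product of operators $w_{xy}$. Its *size* is the sum of $1+|x-y|$ over its factors. An operator is *tame* if it is a linear combination of terms $g^m\times\text{word}$ with $0\le m\le C$, where the sizes and the absolute sum of the coefficients are at most $C$. We write $A\equiv B$ if $A-B$ is $g$ times a tame operator.

The commutation relations give

$$
[w_{xy},w_{x'y'}]=\beta\delta_{yx'}(1+gw_{xy'})-\beta\delta_{xy'}(1+gw_{x'y}),\tag{2.4a}
$$

$$
(1+gw_{xy})(1+gw_{yz})=(1+gw_{xz})\big[1+gq_y+\beta g^2(1-\delta_{yz})\big],\tag{2.4b}
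$$

$$
[w_{yz},\Phi_x]=-\beta g\,\delta_{xy}\Phi_z .\tag{2.4c}
$$

Equation (2.4b) implies $w_{xy}+w_{yz}\equiv w_{xz}+q_y$, so that

$$
w_{xy}\equiv\tfrac12(q_x+q_y)+ij_{xy},\qquad j_{xz}\equiv j_{xy}+j_{yz}.\tag{2.5}
$$

We call the $q_x$ and the nearest-neighbor currents $j_e$ *letters*. By Eq. (2.5), every word is equivalent under $\equiv$ to a combination of products of equally many letters.

Let $\Delta$ be the lattice Laplacian and $m_x=q_x-\frac t2\Delta q_x$. The equation of motion is $[K,\Phi_x]=\beta(t\Delta\Phi_x-gq_x\Phi_x)$. It yields

$$
[K,q_x]=2i\beta t\sum_{y\sim x}j_{xy},\qquad [K,j_{xy}]\equiv i\beta(m_y-m_x),\tag{2.6a}
$$

$$
[K,\Phi_x]=\beta g\Big\{t\sum_{y\sim x}\big[\Phi_xw_{xy}-\Phi_y(q_x+\beta g)\big]-\Phi_x(q_x-\beta g)\Big\}.\tag{2.6b}
$$

Each term of $K$ is tame, because

$$
g^{-2}(\Phi_x-\Phi_y)^\dagger(\Phi_x-\Phi_y)=w_{xy}w_{yx}-q_xq_y-\beta(1+gq_x),\tag{2.7}
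$$

and the on-site term equals $\frac12q_x^2-\frac\beta2(1+gq_x)$.

### 2.2 Bounds on basic expectations

**Lemma 1.** *Every tame operator satisfies $|\langle A\rangle|\le\lambda^C$.*

*Proof. Step 1: density.* Consider the Gibbs state of the model on any subgraph of the torus, with eigenvalues $p_i$. The inequality $p_i\ln(p_j/p_i)\le p_j-p_i$ gives
$$
\langle B^\dagger[B,K]\rangle\le\langle[B,B^\dagger]\rangle .
$$
Take $B=\Phi_x$ at a site where $r=\langle\Phi_x^\dagger\Phi_x\rangle$ is largest. The hopping contribution is nonnegative by the Schwarz inequality. Hence $r^2-(1+U)r\le g^2$, and $r\le C$.

The bond terms of $K$ are nonnegative. The Peierls–Bogoliubov inequality therefore shows that deleting a bond changes $\ln Z$ by at most $Cg^{-2}$. In particular, the limit defining $\omega$ exists.

*Step 2: local energy.* Let $\mathcal E_x$ be the sum of the terms of $\mathcal E$ involving $x$, and let $h_x=g^{-2}:\!\mathcal E_x(\Phi)\!:$. We show that

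$$
\mathrm{Tr}\,e^{-K+h_0/2}\le e^{\lambda^C}Z.\tag{2.8}
$$

Put $X_r=\{|x|_\infty\le r\}$, $R=\lceil\lambda^2\rceil$, and $X=X_{R+1}$. For $\phi\in\mathbb C^X$, let $\mathcal E^{\rm in}(\phi)$ contain the terms of $\mathcal E$ supported in $X$. Let $Z_{\rm out}(\phi)$ be the partition function of the remaining terms of $K$, with $\Phi_x$ replaced by $\phi_x$ on $X$. It has three properties.

- $Z_{\rm out}(\phi)\le Z_{\rm out}(|\phi|)$. Indeed, for $\phi\ge0$ every term of the Trotter expansion in the occupation basis is nonnegative, and the phases of $\phi$ only multiply these terms by phases.
- $\ln Z_{\rm out}$ is a convex function of $\phi$ minus $tg^{-2}\sum|\phi_x|^2$, the sum running over bonds that leave $X$.
- $Z_{\rm out}(\phi)\le e^{Cg^{-2}|X|}Z_{\rm out}(1)$. To see this, delete the boundary bonds and restore them at $\phi=1$, using Step 1.

Set $W=e^{-g^{-2}\mathcal E^{\rm in}}Z_{\rm out}$ and $d\nu=\prod_{x\in X}d^2\phi_x/(\pi U)$. The Berezin–Lieb inequalities [14] state that replacing the modes in $X$ by lower (upper) coherent-state symbols and integrating with $d\nu$ bounds a partition function from below (above). The lower symbols of $\Phi^\dagger\Phi$ and $\Phi^{\dagger2}\Phi^2$ are $|\phi|^2$ and $|\phi|^4$. The upper symbols are $|\phi|^2-U$ and $|\phi|^4-4U|\phi|^2+2U^2$. Since $U/g^2\le C$ and $\sum_X(1+|\phi_x|^2)\le3|X|+\mathcal E^{\rm in}$, we obtain

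$$
Z\ge\int W\,d\nu,\qquad
\mathrm{Tr}\,e^{-K+h_0/2}\le\int e^{\mathcal E_0/(2g^2)+C(|X|+\mathcal E^{\rm in})}\,W\,d\nu .\tag{2.9}
$$

Restrict the first integral to the polydisc of radius $g$ about any $\phi$. Jensen's inequality and the second property give

$$
Z\ge(g^2/U)^{|X|}e^{-C(|X|+\mathcal E^{\rm in}(\phi))}\,W(\phi).\tag{2.10}
$$

We split the second integral in Eq. (2.9) at $\mathcal E^{\rm in}=C_1|X|$, with $C_1$ large. Above this value, the third property bounds the integrand by $W(1)e^{-\mathcal E^{\rm in}}$. Since $\int e^{-\mathcal E^{\rm in}}d\nu\le(C/U)^{|X|}$, Eq. (2.10) bounds this part by $(C/g^2)^{|X|}Z$.

For $\mathcal E^{\rm in}(\phi)\le C_1|X|$, we construct $\tilde\phi$ in the same region such that

$$
e^{\mathcal E_0(\phi)/(2g^2)}W(\phi)\le e\,W(\tilde\phi).\tag{2.11}
$$

Replacing $\phi$ by $|\phi|$ does not decrease the left side or increase $\mathcal E^{\rm in}$, so we may assume $\phi\ge0$. Let $e_r$ be the sum of the terms of $\mathcal E(\phi)$ involving a site of $X_r$. Setting $\phi=1$ on $X_r$ removes $e_r$. It creates bond terms of total size at most $2t(e_{r+1}-e_r)$, because $(\phi_y-1)^2\le(\phi_y^2-1)^2$.

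If $2t(e_{r+1}-e_r)\le e_r/2$ for some $r<R$, this modification lowers $\mathcal E^{\rm in}$ by at least $\mathcal E_0/2$ and leaves $Z_{\rm out}$ unchanged. Otherwise
$$
\mathcal E_0=e_0\le\Big(1+\frac1{4t}\Big)^{-R}C_1|X|\le g^2,
$$
and we take $\tilde\phi=\phi$. This proves Eq. (2.11).

The region has measure at most $(C/U)^{|X|}$. By Eqs. (2.10) and (2.11), it too contributes at most $(C/g^2)^{|X|}Z$. Equation (2.8) follows.

*Step 3: moments.* For a density matrix $\sigma$, write $\sigma(A)=\mathrm{Tr}\,\sigma A$, and let $\mathcal S(\sigma\|\Gamma)$ be its relative entropy. Equation (2.8) and the variational principle give
$$
\sigma(h_x)\le2\zeta,\qquad \zeta=\mathcal S(\sigma\|\Gamma)+\lambda^C .
$$
Thus $q_x^2$ and the bond operator (2.7) have expectations at most $C\zeta$. Writing $w_{xy}=q_x+g^{-1}\Phi_x^\dagger(\Phi_y-\Phi_x)$ and using the Schwarz inequality, we find $|\sigma(w_{xy})|\le C\zeta^{3/4}$ for $|x-y|\le C$.

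Let $Y$ be a Hermitian combination of boundedly many such $w_{xy}$, with bounded coefficients. Choose $\sigma=M\Gamma M/\langle e^Y\rangle$ with $M=e^{Y/2}$. The Lieb–Thirring inequality [16] states that $\mathrm{Tr}(M\Gamma M)^p\le\mathrm{Tr}\,M^p\Gamma^pM^p$ for $p\ge1$. Differentiating at $p=1$ gives

$$
\mathcal S(\sigma\|\Gamma)+\ln\langle e^Y\rangle\le\sigma(Y)+\sigma\big(K-\tfrac12MKM^{-1}-\tfrac12M^{-1}KM\big).\tag{2.12}
$$

Conjugation by $M^{\pm1}$ transforms boundedly many $\Phi_x$ among themselves by a matrix $e^{\pm O(g)}$. The terms of first order in this matrix exponent cancel in Eq. (2.12), and the second order compensates the factor $g^{-2}$ in $K$. What remains is a normal-ordered, number-conserving polynomial of degree at most four, with boundedly many terms and bounded coefficients. Its expectation is at most $C(1+g^2\zeta)$. For small $g$, therefore,

$$
\ln\langle e^Y\rangle\le\lambda^C-\zeta+C\zeta^{3/4}+C(1+g^2\zeta)\le\lambda^C+C .
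$$

Applying this to $\pm Y$ bounds each moment of $Y$ by a power of $\lambda$. By polarization, a symmetrized product of $k$ operators $w$ is a combination of powers $Y^k$. By Eq. (2.4a), a word differs from its symmetrization by shorter words. Induction on $k$ completes the proof. ∎

### 2.3 Expression of the loop series

We now regard $g$ as a formal variable. Introduce $[Q_x,P_y]=i\beta\delta_{xy}$ and substitute

$$
\Phi_x\mapsto e^{igP_x}(1+gQ_x)^{1/2}.\tag{2.13}
$$

This preserves the commutation relations, and hence all identities of Section 2.1. Each word becomes a power series in $g$ whose coefficients are polynomials in $\beta$, the $Q_x$, and differences of the $P_x$. At zeroth order, $q_x\mapsto Q_x$ and $j_{xy}\mapsto P_y-P_x$.

**Lemma 2.** *For every integer $M\ge1$ there are tame bond operators $\theta_e\equiv j_e$ whose oriented sum around each plaquette is $g^M$ times a tame operator.*

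*Proof.* Treat $g$ and $\beta$ as indeterminates. Let $\mathcal A$ be the algebra over $\mathbb C[g,\beta]$ generated by the $w_{xy}$ on the sites of one bond or one plaquette. Fix one of these sites, $o$.

By Eqs. (2.4a) and (2.5), the quotient $\mathcal A/g\mathcal A$ is spanned over $\mathbb C[\beta]$ by ordered monomials in the $q_x$ and the $j_{ox}$ with $x\ne o$. Their zeroth-order images are ordered monomials in $Q_x$ and $P_x-P_o$, which are linearly independent. So an element with image $O(g)$ lies in $g\mathcal A$. Iterating, an element with image $O(g^M)$ lies in $g^M\mathcal A$.

Every polynomial in $Q_x$, $Q_y$, and $P_y-P_x$ is a zeroth-order image. We can therefore correct $j_{xy}$ order by order to obtain $\theta_{xy}$ with image $P_y-P_x+O(g^M)$. The plaquette sum then has image $O(g^M)$. ∎

By Eq. (2.7), $K$ maps to $\sum_{n\ge0}g^nK_n$, where each $K_n$ is a sum of translates of a local polynomial and

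$$
K_0=t\sum_{\langle xy\rangle}\Big[(P_x-P_y)^2+\tfrac14(Q_x-Q_y)^2\Big]+\tfrac12\sum_xQ_x^2-\beta V\big(td+\tfrac12\big).\tag{2.14}
$$

The variable $\bar Q=V^{-1/2}\sum_xQ_x$ commutes with all gauge-invariant expressions. Let $\mathrm{tr}$ denote integration over $\bar Q\in\mathbb R$ combined with the trace over the oscillators with $k\ne0$. The *loop series* are the Dyson series about $K_0$ of

$$
Z_{\rm f}=\mathrm{tr}\,e^{-K},\qquad
\langle A\rangle_{\rm f}=Z_{\rm f}^{-1}\,\mathrm{tr}\,e^{-K}A,\qquad
G^{\rm f}_s(A,B)=\langle Ae^{-sK}Be^{sK}\rangle_{\rm f}.\tag{2.15}
$$

For $0\le s\le1$, the $QQ$ and $PP$ propagators are respectively $\beta\varepsilon_k/E_k$ and $\beta E_k/(4\varepsilon_k)$ times
$$
\frac{\cosh[\beta E_k(\frac12-s)]}{\sinh(\beta E_k/2)} .
$$
The mixed propagators have modulus at most $\beta/2$, and $\bar Q$ has variance one. Since $P$ occurs only through differences, every line of a Feynman graph is bounded uniformly in $k$ and $T\ge T_0$.

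Treat $A$ as a single vertex. Each coefficient of $\langle A\rangle_{\rm f}$, and each coefficient of positive order of $V^{-1}\ln Z_{\rm f}$, is then a finite sum of connected graphs. Each graph is a time integral of a normalized momentum sum, with a bounded integrand that is continuous almost everywhere. These coefficients are thus bounded by $C$ and converge as $L\to\infty$.

We need one further bound. For a real function $\alpha$ on bonds, write $j(\alpha)=\sum_e\alpha_ej_e$. Reflection symmetry gives $\langle j_e\rangle_{\rm f}=0$, so only graphs connecting $j_e$ to $A$ contribute to $G_s^{\rm f}(A,j_e)$. Their Fourier transforms in the position of $e$ are again normalized sums of bounded functions. Parseval's identity gives

$$
\big|\text{each coefficient of }G_s^{\rm f}(A,j(\alpha))\big|\le C\|\alpha\|_2 .\tag{2.16}
$$

### 2.4 Equilibrium conditions

The exact Green's function is $G_s(A,B)=\mathrm{Tr}\,\Gamma^{1-s}A\Gamma^sB$. Both $G$ and $G^{\rm f}$ satisfy

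$$
\partial_sG_s(A,B)=-G_s(A,[K,B]),\qquad
\int_0^1G_s(A,[K,B])\,ds=\langle[A,B]\rangle ,\tag{2.17}
$$

by cyclicity of the trace. These identities also hold for *charged pairs* $(A\Phi_x^\dagger,\Phi_yB)$ with $A,B$ tame and $|x-y|\le C$. In the formal case, the factors $\exp(\mp igV^{-1}\sum_zP_z)$ in such a pair merely translate the integration variable $\bar Q$.

Since $p_i^{1-s}p_j^s\le p_i+p_j$, we have

$$
|G_s(A,B)|^2\le\langle A^\dagger A+AA^\dagger\rangle\langle B^\dagger B+BB^\dagger\rangle .\tag{2.18}
$$

Next, multiply each hopping term $\Phi_x^\dagger\Phi_y$ by $e^{irg\alpha_{xy}}$, with $\alpha_{yx}=-\alpha_{xy}$. The Trotter expansion shows that $Z$ is largest at $r=0$. Taking the second derivative there gives

$$
4t^2\int_0^1G_s(j(\alpha),j(\alpha))\,ds\le t\sum_{\langle xy\rangle}\alpha_{xy}^2\langle\Phi_x^\dagger\Phi_y+\Phi_y^\dagger\Phi_x\rangle\le C\|\alpha\|_2^2 .
$$

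The form $\int_0^1G_s(A^\dagger,B)\,ds$ is positive. The Schwarz inequality and Lemma 1 therefore give, for tame $A$,

$$
\Big|\int_0^1G_s(A,j(\alpha))\,ds\Big|\le\lambda^C\|\alpha\|_2 .\tag{2.19}
$$

**Proposition 3.** *Let $[\,\cdot\,]_{<n}$ denote truncation to powers of $g$ below $n$. For every $n\ge0$ and every tame or charged pair,*

$$
\big|G_s-[G_s^{\rm f}]_{<n}\big|\le\lambda^C\big(g^n+L^{-d/2}\big),\qquad 0\le s\le1 .\tag{2.20}
$$

*Proof.* The case $n=0$ follows from Eqs. (2.18) and (2.4c) and Lemma 1. Assume the statement for $n$, for all sizes. Put
$$
D_s=G_s-[G_s^{\rm f}]_{<n+1},\qquad D(A)=D_0(A,1).
$$
Write $\approx$ for equality up to $\lambda^C(g^{n+1}+L^{-d/2})$. By the induction hypothesis, any term of $D_s$ with an explicit factor $g$ is $\approx0$. We may thus use the relation $\equiv$ inside $D_s$.

*Reduction to equal times.* Let $\mathcal L$ be the linear map on letters defined by the right sides of Eq. (2.6a). Extend it to formal products of letters by the Leibniz rule. It is bounded in the $\ell^1$ norm of the coefficients, and $[K,B]\equiv\mathcal LB$. By Eq. (2.17), the $r$-derivative of $D_r(A,e^{-(s-r)\mathcal L}B)$ is $\approx0$. The same holds for charged pairs, because Eq. (2.6b) has a factor $g$. Since $\Phi_x^\dagger\Phi_y\equiv1$, we obtain

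$$
D_s(A\Phi_x^\dagger,\Phi_yB)\approx D(Ae^{-s\mathcal L}B)\approx D_s(A,B).\tag{2.21}
$$

It remains to prove $D\approx0$ on products of letters. We use a second induction, on the number of letters, starting from $D(1)=0$. Suppose the claim holds for at most $k$ letters, and let $A$ be a product of $k$ letters. For a combination $\xi$ of letters, define

$$
I(\xi)=\int_0^1D_s(A,\xi)\,ds\approx D(A\,\mathcal M\xi),\qquad \mathcal M=\int_0^1e^{-s\mathcal L}ds .
$$

The map $\mathcal L$ is a finite-range matrix convolution. Its Fourier symbol at momentum $p$ has eigenvalues in $\{0,\pm\beta E_p\}$, which are real, so the symbol of $\mathcal M$ is invertible. By Wiener's lemma and periodization, $\mathcal M^{-1}$ is bounded on $\ell^1$, uniformly in $L$ and $0\le\beta\le1/T_0$. It therefore suffices to show $I(\xi)\approx0$ for each letter.

*Longitudinal current.* For a function $f$ on sites, put $q(f)=\sum_xf_xq_x$. Equation (2.6a) gives $[K,q(f)]=-2i\beta t\,j(\nabla f)$ exactly. Hence
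$$
-2it\,I(j(\nabla f))=D\big(\beta^{-1}[A,q(f)]\big).
$$
Since $\beta^{-1}[w_{xy},q(f)]=(f_y-f_x)(1+gw_{xy})$, the right side contains only shorter products and terms with a factor $g$. Thus

$$
I(j(\nabla f))\approx0\quad\text{whenever }\|\nabla f\|_\infty\le C\lambda .\tag{2.22}
$$

*Density.* Apply the second identity (2.17) to the pair $(A\Phi_x^\dagger,\Phi_x)$ and divide by $\beta g$. By Eq. (2.4c), the operator $(\beta g)^{-1}[A\Phi_x^\dagger,\Phi_x]$ is equivalent to a combination of products of fewer than $k$ letters. Equations (2.5), (2.6b), and (2.21) then give
$$
I\Big(-m_x+it\sum_{y\sim x}j_{xy}\Big)\approx0 .
$$
By Eq. (2.22), $I(m_x)\approx0$. The kernel of $(1-\frac t2\Delta)^{-1}$ has $\ell^1$ norm one, so $I(q_x)\approx0$.

*Full current.* On bond functions, $-\Delta=\nabla\nabla^*+\mathrm{curl}^*\mathrm{curl}$, and $\Delta$ acts componentwise. With $\tau=g^{-4(n+1)}$, we decompose
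$$
\delta_e=\alpha_0+\nabla f+\mathrm{curl}^*\alpha_2,
$$
where
$$
\alpha_0=e^{\tau\Delta}\delta_e,\qquad f=\int_0^\tau\nabla^*e^{r\Delta}\delta_e\,dr,\qquad
\alpha_2=\int_0^\tau\mathrm{curl}\,e^{r\Delta}\delta_e\,dr .
$$
The first and second differences of the lattice heat kernel have $\ell^1$ norms at most $C(1+r)^{-1/2}$ and $C(1+r)^{-1}$. Its $\ell^2$ norm is at most $C(r^{-d/4}+L^{-d/2})$. Consequently,

$$
\|\alpha_0\|_2\le C(g^{n+1}+L^{-d/2}),\qquad
\|\nabla f\|_1+\|\mathrm{curl}^*\alpha_2\|_1\le C\lambda,\qquad
\|\alpha_2\|_1\le Cg^{-2(n+1)} .
$$

The contribution of $\alpha_0$ to $I(j_e)$ is $\approx0$ by Eqs. (2.16) and (2.19). That of $\nabla f$ is $\approx0$ by Eq. (2.22).

In the last contribution, replace $j$ by the operators $\theta$ of Lemma 2 with $M=3(n+1)$. The difference is $g$ times a combination of words with $\ell^1$ norm at most $C\lambda$, so it contributes $\approx0$. Finally, $\theta(\mathrm{curl}^*\alpha_2)=(\mathrm{curl}\,\theta)(\alpha_2)$. The truncated formal contribution of this operator vanishes. Its exact contribution is at most $\lambda^Cg^M\|\alpha_2\|_1\approx0$.

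Hence $I(j_e)\approx0$, and both inductions close. ∎

## 3. Results

### 3.1 Expansion to all orders

Write $\int_k=\int d^dk/(2\pi)^d$ over the Brillouin zone. The Bogoliubov term is

$$
\omega_0=\int_k\Big[\tfrac12(E_k-\varepsilon_k-1)+T\ln(1-e^{-\beta E_k})\Big].\tag{3.1}
$$

For $n\ge1$, let $a_n$ be the infinite-volume limit of the coefficient of $g^{2n}$ in $V^{-1}\ln Z_{\rm f}$, and put $\omega_n=-T^{n+1}a_n$. By Section 2.3, $a_n$ is a finite sum of absolutely convergent Feynman integrals and is bounded uniformly in $T\ge T_0$.

**Theorem 1.** *For every $d\ge1$, $t>0$, $T_0>0$, and $N\ge0$, there are $c,C>0$ such that*

$$
\Big|\,\omega+\frac1{2U}-\sum_{n=0}^NU^n\omega_n(T)\Big|\le C\,T\,(UT)^{N+1}\tag{3.2}
$$

*whenever $T\ge T_0$ and $0<UT\le c$.*

*Likewise, let $A$ be a fixed gauge-invariant monomial in $\Phi$ and $\Phi^\dagger$. Every infinite-volume limit point of $\langle A\rangle$ agrees with its loop series through order $(UT)^N$, up to $C(UT)^{N+1}$. Here $c$ and $C$ also depend on $A$.*

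For $d\ge3$, the ideal-gas critical temperature at density $1/U$ is of order $1/U$. The estimate thus holds up to a small fixed fraction of that temperature.

*Proof.* The substitution (2.13) is invariant under $(g,Q,P)\to-(g,Q,P)$, so only even powers of $g$ occur. The statement about $A$ follows from Proposition 3, used at a higher order to absorb the logarithms.

At fixed $T$, direct differentiation gives

$$
g^3\partial_g\big(V^{-1}\ln Z\big)=1-\langle\Phi_0^{\dagger2}\Phi_0^2\rangle .\tag{3.3}
$$

In the formal model, differentiation at fixed $c_x$ is the derivation
$$
g\partial_g+\sum_x\big[(Q_x+2/g)\partial_{Q_x}-P_x\partial_{P_x}\big].
$$
On the modes $k\ne0$, the sum acts as a commutator and does not contribute to the trace. On $\bar Q$, integration by parts replaces it by $-1$. Hence $Z_{\rm f}$ obeys Eq. (3.3) with an additional term $g^2/V$.

Apply Proposition 3 with $n=2N+5$, integrate from $g'$ to $g$, and let first $L\to\infty$ and then $g'\to0$. This proves Eq. (3.2), with $\omega_0$ replaced by $\lim_{U\to0}[\omega+1/(2U)]$. It remains to identify this limit at fixed $T$.

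*Upper bound.* Substitute $c_x=U^{-1/2}+\psi_x$. Then $H+V/(2U)$ is the sum of

$$
H_B=\sum_k\Big[(\varepsilon_k+1)\psi_k^\dagger\psi_k+\tfrac12(\psi_k\psi_{-k}+\text{h.c.})\Big],\tag{3.4}
$$

a cubic term, and $U$ times a quartic term. Use the Gibbs state of $H_B+\eta\sum_k\psi_k^\dagger\psi_k$ as a trial state. Letting $U\to0$ and then $\eta\downarrow0$ shows that the limit is at most $\omega_0$.

*Lower bound.* Tile the torus by cubes $X$ of side $R=\lceil\lambda^2\rceil$, and drop the bonds between them. Subadditivity of the entropy $\mathcal S$ gives
$$
\ln Z\le\sum_X\big[\mathcal S(\Gamma_X)-\langle K_X\rangle\big],
$$
where $\Gamma_X$ is the reduced state.

In one cube, let $\psi_x$ be $c_x$ with the constant mode removed. Let $\mathcal N$ be the particle number, $\mathcal N_{\rm ex}=\sum_x\psi_x^\dagger\psi_x$, and $\bar q=|X|^{-1}\sum_xq_x$. As in Ref. [17], label states by $\mathcal N$ and their excitations. This embeds the Fock space isometrically in the tensor product of $\ell^2(\mathbb N_0)$ with the excitation Fock space. There,

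$$
q_x=\bar q+\sqrt\beta\big(\sqrt{1+y}\,\psi_x+\text{h.c.}\big)+\beta g\Big(\psi_x^\dagger\psi_x-\frac{\mathcal N_{\rm ex}}{|X|}\Big),\qquad
y=g\bar q-\frac{U\mathcal N_{\rm ex}}{|X|}.
$$

The kinetic energy $\mathcal T_X$ of the cube commutes with $\mathcal N_{\rm ex}$, and $\mathcal N_{\rm ex}\le CR^2\mathcal T_X$. By Eq. (2.7) and Lemma 1, each moment of $\bar q$ and $\mathcal N_{\rm ex}$ is at most $\lambda^C$. Since $|\sqrt{1+y}-1|\le|y|$, we obtain $\langle K_X\rangle=\langle K_X'\rangle+O(g\lambda^C)$, where

$$
K_X'=\frac{|X|}2\bar q^{\,2}+\beta\mathcal T_X+\frac\beta2\sum_x(\psi_x+\psi_x^\dagger)^2-\frac\beta2|X| .
$$

The variational principle gives $\mathcal S(\Gamma_X)-\langle K_X'\rangle\le\ln\mathrm{Tr}\,e^{-K_X'}$. The sum over $\mathcal N$ contributes $O(\lambda)=o(|X|)$. The other modes give $-\beta|X|$ times a Riemann sum for Eq. (3.1), over the nonzero Neumann momenta. Letting $g\to0$ shows that the limit is at least $\omega_0$. ∎

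### 3.2 Comparison with the HFB theory

We now take $d\ge3$ and fix $T>0$. Put $f_k=(e^{\beta E_k}-1)^{-1}$, $S_k=\varepsilon_k/E_k$, and

$$
\rho=\int_k\Big[\frac{\varepsilon_k+1}{2E_k}(1+2f_k)-\frac12\Big],\qquad F=-\int_k\frac{1+2f_k}{2E_k}.\tag{3.5}
$$

For $k_1+k_2+k_3=0$, with subscripts labeling the momenta, define

$$
b_\pm=\frac{3S_1S_2S_3\mp S_1\mp S_2-S_3}{2\sqrt{S_1S_2S_3}},\qquad \delta_\pm=E_1+E_2\pm E_3,
$$

$$
n_+=(1+f_1)(1+f_2)(1+f_3)-f_1f_2f_3,\qquad n_-=(1+f_1)(1+f_2)f_3-f_1f_2(1+f_3),
$$

$$
\Sigma_\pm=\kappa_\pm\int_{k_1}\!\int_{k_2}b_\pm^2\,\frac{n_\pm}{\delta_\pm},\qquad \kappa_+=\frac16,\quad\kappa_-=\frac12 .\tag{3.6}
$$

The term $\Sigma_+$ describes the creation or annihilation of three quasiparticles. The term $\Sigma_-$ describes Beliaev decay and Landau merging.

Each $n_\pm$ equals its first product times $1-e^{-\beta\delta_\pm}$. Hence $0<n_\pm/\delta_\pm\le C/(E_1E_2E_3)$, including on the resonance surface $\delta_-=0$. The integrands are bounded by $C\sum_{i<j}|k_i|^{-2}|k_j|^{-2}$. The integrals therefore converge, as do their Riemann sums, and both are strictly positive.

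Let $\omega_{\rm HFB}$ be the infimum of the variational grand potential per site over homogeneous Gaussian states with real condensate and pair amplitudes, as in Ref. [1].

**Theorem 2.** *For $d\ge3$ and $T>0$,*

$$
\omega_1=-\rho^2-2\rho F-\Sigma_+-\Sigma_-,\qquad
\lim_{U\to0}\frac{\omega_{\rm HFB}-\omega}{U}=\Sigma_++\Sigma_- .\tag{3.7}
$$

*Proof.* We first change variables in $Z_{\rm f}$. Let $\bar c=V^{-1/2}\sum_xc_x$. The formal series $z=\bar c\,(\bar c^\dagger\bar c)^{-1/2}$ is unitary. For $k\ne0$, the operators $\psi_k=z^\dagger c_k$ are gauge invariant and canonical, and
$$
\psi_k=\beta^{-1/2}\big(\tfrac12Q_k+iP_k\big)+O(g).
$$
Every derivation of the polynomial oscillator algebra that annihilates $\bar Q$ is a commutator with a polynomial. Order by order, this change of variables is thus a conjugation, and it leaves $\mathrm{tr}$ invariant.

We may therefore compute with the $\psi_k$, using $\bar c^\dagger\bar c=(V+g\sqrt V\bar Q)/U-\mathcal N_{\rm ex}$. Put
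$$
\Pi=\tfrac12\sum_x(\psi_x^2+\text{h.c.}),\qquad H_3=\sum_x(\psi_x^{\dagger2}\psi_x+\text{h.c.}).
$$
The terms of $H+V/(2U)$ that contribute extensively through order $U$ are

$$
\frac T2\bar Q^2+H_B+\sqrt U\Big[H_3+\sqrt{\frac TV}\,\bar Q(\mathcal N_{\rm ex}+\Pi)\Big]
+\frac U2\sum_x\psi_x^{\dagger2}\psi_x^2-\frac UV\Big(\frac32\mathcal N_{\rm ex}^2+\mathcal N_{\rm ex}\Pi\Big),\tag{3.8}
$$

with $k=0$ omitted from $H_B$. The covariances of $\mathcal N_{\rm ex}/V$ and $\Pi/V$ are $O(V^{-2}\sum_{k\ne0}|k|^{-4})$ and tend to zero. The perturbations other than $H_3$ thus contribute

$$
\tfrac12(2\rho^2+F^2)-\big(\tfrac32\rho^2+\rho F\big)-\tfrac12(\rho+F)^2=-\rho^2-2\rho F
$$

to $\omega_1$.

To treat $H_3$, diagonalize $H_B$ by $\psi_k=u_k\gamma_k+v_k\gamma_{-k}^\dagger$, where $u_k\pm v_k=S_k^{\pm1/2}$. Then

$$
H_3=V^{-1/2}\sum_{k_1+k_2+k_3=0}\big(\kappa_+b_+\gamma_{k_1}^\dagger\gamma_{k_2}^\dagger\gamma_{k_3}^\dagger+\kappa_-b_-\gamma_{k_1}^\dagger\gamma_{k_2}^\dagger\gamma_{-k_3}+\text{h.c.}\big).\tag{3.9}
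$$

By Wick's theorem, its second-order contribution $-(2V)^{-1}\int_0^\beta\langle H_3(\tau)H_3\rangle_{H_B}\,d\tau$ tends to $-\Sigma_+-\Sigma_-$. This proves the formula for $\omega_1$.

Now consider a Gaussian state with condensate density $n_0$, depletion $\rho'$, and on-site pair amplitude $F'$. Put $n=n_0+\rho'$ and $\sigma=\rho'+F'$. Let $\mathcal F_0$ be its kinetic energy minus $T$ times its entropy, per site. Both $\sigma$ and $\mathcal F_0$ are bounded below. The Bogoliubov functional $\mathcal F_B=\mathcal F_0+\sigma$ has minimum $\omega_0$. Wick's theorem gives two forms of the variational grand potential $\mathcal F$:

$$
\begin{aligned}
\mathcal F+\frac1{2U}&=\mathcal F_0+\frac{(Un-1)^2}{2U}+Un_0\sigma+\frac U2(\rho'^2+F'^2)\\
&=\mathcal F_B+U(F'^2-\sigma^2)+\frac{(Un+U\sigma-1)^2}{2U}.
\end{aligned}\tag{3.10}
$$

For the Bogoliubov state with $n_0=1/U-2\rho-F$, this equals $\omega_0-U(\rho^2+2\rho F)$.

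Conversely, take any states for which Eq. (3.10) is at most $\omega_0+CU$. The first line implies $Un\to1$, $U\rho'\to0$, and then $|\sigma|\le C$. The second line then gives $\mathcal F_B\to\omega_0$. Minimizing the perturbed quadratic functionals yields

$$
\mathcal F_B+r\sigma\ge\omega_0+r(\rho+F)+o(r)\quad(r\to0),\qquad
\mathcal F_B+r\rho'\ge\omega_0+r\rho+o(r)\quad(r\downarrow0).
$$

Here differentiation under the momentum integral is justified by the integrability of $|k|^{-2}$. It follows that $\sigma\to\rho+F$ and $\liminf\rho'\ge\rho$. Hence $\limsup F'\le F<0$, and $\liminf(F'^2-\sigma^2)\ge-\rho^2-2\rho F$. We conclude that

$$
\omega_{\rm HFB}=-\frac1{2U}+\omega_0-U(\rho^2+2\rho F)+o(U).\tag{3.11}
$$

Theorem 1 completes the proof. ∎

The vertex $b_+$ is, up to normalization, the weak-coupling limit of the variational coefficient in Ref. [1]. With unperturbed propagators, the second-order functional of that work equals $-U\Sigma_+$ per unit volume. Theorem 2 confirms the sign and order found there. It also shows that this term is strictly smaller than the true gain at every $T>0$, since the $\gamma^\dagger\gamma^\dagger\gamma$ processes add $U\Sigma_-$.

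The additional term is substantial at high temperatures. As $T\to\infty$, both $T^{-2}n_\pm/\delta_\pm$ tend to $1/(E_1E_2E_3)$. The three cyclic permutations of $b_-$ sum to at least $|b_+|$, so their squares sum to at least $b_+^2/3$. Thus $\lim_{T\to\infty}\Sigma_-/\Sigma_+\ge1/3$.

## 4. Summary

We have shown that the loop expansion of the lattice Bose gas is asymptotic to all orders in the thermodynamic limit, with expansion parameter $UT$. This holds for the grand potential and for local gauge-invariant correlations. It includes one and two dimensions, where there is no condensate at finite temperature. For $d\ge3$, the exact gain over HFB theory is $U(\Sigma_++\Sigma_-)+o(U)$, so no further correlations can lower the grand potential at this order.

The cutoff is held fixed relative to the healing wavenumber, which differs from the dilute limit at a fixed potential studied in Refs. [6–8,10]. The constants are not explicit and are not uniform as $T_0\to0$. For the spherical cutoff we prove only the upper bound below, because the positivity used in Section 2 is lost.

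## Appendix: Connection to the Variational Formalism with a Spherical Cutoff

Consider the model of Ref. [1] in a three-dimensional periodic box of volume $V$:

$$
H=\sum_{|k|\le k_c}\Big(\frac{k^2}{2m}-1\Big)c_k^\dagger c_k+\frac U2\int c^\dagger(x)^2c(x)^2\,dx,\qquad
c(x)=V^{-1/2}\sum_{|k|\le k_c}c_ke^{ikx}.
$$

Use Eqs. (3.1), (3.5), and (3.6) with $\varepsilon_k=k^2/2m$ and all momenta restricted to the ball. The proof of Eq. (3.11) applies without change.

A cubic trial Hamiltonian is unbounded below and has no normalizable Gibbs state. We therefore introduce the correlations by a unitary transformation. Cubic generators of this kind are standard in upper bounds for the dilute gas [7,10].

**Theorem 3.** *For this model, at fixed $m$, $k_c$, and $T>0$,*

$$
\liminf_{U\to0}\frac{\omega_{\rm HFB}-\omega}{U}\ge\Sigma_++\Sigma_->\Sigma_+ ,
$$

*where $\omega$ is the upper limit, as $V\to\infty$, of the grand potential per volume.*

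*Proof.* Write $c(x)=\sqrt{n_0}+\psi(x)$ with $n_0=1/U-2\rho-F$. Let $\Gamma_0$ be the vacuum of the zero mode of $\psi$ times the Bogoliubov Gibbs state of the other modes. This state attains Eq. (3.11). Apart from constants and terms involving only the zero mode,
$$
H=H_B+\sqrt U\,H_3+UH',
$$
where $H'$ is the integral of a polynomial of degree four in $\psi(x),\psi^\dagger(x)$ with bounded coefficients.

Consider Hermitian fields $\varphi(x)=V^{-1/2}\sum_k(\hat\varphi(k)e^{ikx}\gamma_k+\text{h.c.})$, with $\hat\varphi$ smooth and compactly supported in $0<|k|<k_c$. Let $J$ be Hermitian and equal to the integral over $x$ of a finite sum of products of three such fields. Define the bounded operator $J_\eta$ by replacing each $\varphi$ by $\eta^{-1}\sin\eta\varphi$ and taking the Hermitian part. Our trial state is
$$
e^{-i\sqrt UJ_\eta}\,\Gamma_0\,e^{i\sqrt UJ_\eta},
$$
which has the same entropy as $\Gamma_0$.

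Each commutator with $J_\eta$ introduces a factor that decays rapidly in the new position. Up to three nested commutators with $H_B$, $H_3$, or $H'$ are therefore integrals of total weight at most $C_\eta V$. Their integrands are products of Weyl operators and at most four fields.

These integrands have bounded expectations in $e^{-isJ_\eta}\Gamma_0e^{isJ_\eta}$ for $|s|\le1$. Indeed, for the linear fields that occur, $[J_\eta,\varphi]$ and $[\varphi',[J_\eta,\varphi]]$ are bounded uniformly in $V$. Integrating the Heisenberg equation bounds the second moments of one field, and then of a product of two fields. The Schwarz inequality covers products of up to four.

Since $\langle[J_\eta,H_B]\rangle_{\Gamma_0}=0$, Taylor's formula shows that the energy changes by

$$
U\Big\langle i[J_\eta,H_3]-\tfrac12[J_\eta,[J_\eta,H_B]]\Big\rangle_{\Gamma_0}+O(C_\eta U^{3/2}V).\tag{A.1}
$$

Divide by $UV$ and take the limits $V\to\infty$, $U\to0$, and $\eta\to0$, in that order. The last limit replaces $J_\eta$ by $J$. This follows from dominated convergence and the identity $\eta^{-1}\sin\eta\varphi=\varphi\int_0^1\cos(r\eta\varphi)\,dr$.

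Choose $J$ of the form (3.9), with $b_\pm$ replaced by $iy_\pm$. Here the $y_\pm$ are real, have the symmetries of $b_\pm$, and are finite sums of products of smooth functions with the above support property. Wick's theorem evaluates the limit of Eq. (A.1) as

$$
\sum_\pm\kappa_\pm\int_{k_1}\!\int_{k_2}n_\pm\big(2y_\pm b_\pm+y_\pm^2\delta_\pm\big).\tag{A.2}
$$

Let $0\le\chi_\pm\le1$ be smooth cutoffs with the same symmetries, vanishing near the null sets $k_i=0$, $|k_i|=k_c$, and $\delta_\pm=0$. The functions $-\chi_\pm b_\pm/\delta_\pm$ can be approximated uniformly by admissible $y_\pm$. Letting $\chi_\pm\uparrow1$ almost everywhere, Eq. (A.2) tends to $-\Sigma_+-\Sigma_-$. The variational principle proves the theorem. ∎

## References

1. A. Kirikoshi, W. Kohno, and T. Kita, arXiv:1905.12211.
2. E. Braaten and A. Nieto, Eur. Phys. J. B **11**, 143 (1999).
3. S. A. Morgan, J. Phys. B **33**, 3847 (2000).
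4. H. Kleinert, Z. Narzikulov, and A. Rakhimov, arXiv:1108.4695.
5. V. N. Popov, *Functional Integrals and Collective Excitations* (Cambridge University Press, 1987).
6. R. Seiringer, Commun. Math. Phys. **279**, 595 (2008); J. Yin, J. Stat. Phys. **141**, 683 (2010).
7. F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer, and A. Triay, arXiv:2304.02405; F. Haberberger, C. Hainzl, B. Schlein, and A. Triay, arXiv:2405.03378.
8. M. Brooks, J. Oldenburg, and D. Saint Aubin, arXiv:2612.40757.
9. A. Deuchert, P. T. Nam, and M. Napiórkowski, arXiv:2501.19396.
10. M. Brooks, J. Oldenburg, D. Saint Aubin, and B. Schlein, *Third Order Upper Bound for the Ground State Energy of the Dilute Bose Gas*, preprint (2025).
11. L. Boßmann, S. Petrat, and R. Seiringer, Forum Math. Sigma **9**, e28 (2021); Z. Ammari, S. Farhat, and S. Petrat, *Expansion of the Many-body Quantum Gibbs State of the Bose–Hubbard Model on a Finite Graph*, Doc. Math. (2025).
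12. J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb, and T. Spencer, Commun. Math. Phys. **78**, 545 (1981); A. Giuliani and S. Ott, arXiv:2302.07299. For a renormalization-group approach, see T. Balaban, Commun. Math. Phys. **167**, 103 (1995).
13. M. Gaudin, Nucl. Phys. **15**, 89 (1960).
14. E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. Lett. **94**, 080401 (2005).
15. K.-O. Widman, Manuscripta Math. **5**, 299 (1971).
16. E. H. Lieb and W. Thirring, in *Studies in Mathematical Physics* (Princeton University Press, 1976), p. 269.
17. M. Lewin, P. T. Nam, S. Serfaty, and J. P. Solovej, Commun. Pure Appl. Math. **68**, 413 (2015).
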